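\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}_m}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\bs}{\mathfrak{b}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\mult}{\operatorname{mult}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
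\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[Plt blowups of bounded log discrepancy]{Uniform K-stability and plt blowups of bounded log discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an $n$-dimensional log Fano pair of volume $V$ whose boundary coefficients are at least $b$. We prove that its K-semistability and its uniform K-stability are decided by the divisors of log discrepancy at most $\max\{n,C_nb^{1-n}V^{2-n}\}$, and that the order $b^{1-n}V^{2-n}$ is optimal. Plt blowups suffice if $C_n$ is replaced by an explicit function of $n$ and the alpha invariant. We also obtain an explicit constant of uniform K-stability.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The ground field $\Bbbk$ is algebraically closed of characteristic zero. Throughout, $(X,\Delta)$ is a \emph{log Fano pair} of dimension $n\geq 2$: a projective klt pair, with $\Delta$ an effective $\Q$-divisor, for which $L:=-(K_X+\Delta)$ is ample. We put $V:=(L^{\cdot n})$, and we fix a rational number $b\in(0,1]$ which is at most every nonzero coefficient of $\Delta$. The valuative criterion \cite{Fa,Li} expresses K-stability through the prime divisors over $X$. We ask how large the log discrepancies of the divisors in this test have to be.

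\begin{definition}
Let $F$ be a prime divisor over $X$, with log discrepancy $A(F)$ with respect to $(X,\Delta)$.
\begin{enumerate}
\item We put $\tau(F):=\sup\{x\mid\vol(L-xF)>0\}$ and
\[
S(F):=\frac1V\int_0^\infty\vol(L-xF)\,dx,\qquad
\beta(F):=A(F)-S(F),\qquad\hat\beta(F):=\frac{\beta(F)}{A(F)}.
\]
(The invariant $\beta$ of \cite{Fb} is $V$ times ours, and $\hat\beta$ is the same.)
\item We put $\alpha:=\inf_FA(F)/\tau(F)$ and $\delta:=\inf_FA(F)/S(F)$ (see \cite{FO,BJ}). We call $F$ a \emph{minimizer} if $A(F)=\delta S(F)$.
\item We call $F$ \emph{plt-type} if it lies on a normal projective birational model $Y\to X$ such that $-F$ is $\Q$-Cartier and ample over $X$ and $(Y,\Delta_Y+F)$ is plt. Here $\Delta_Y$ is the strict transform of $\Delta$ with $F$ omitted.
\end{enumerate}
\end{definition}

By \cite[Proposition 2.1 and Lemma 2.2]{Fb},
\begin{equation}\label{St}
\frac{\tau(F)}{n+1}\leq S(F)\leq\frac{n}{n+1}\tau(F).
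\end{equation}
The pair is K-semistable if and only if $\delta\geq1$, and uniformly K-stable if and only if $\delta>1$. We start from the following results.

\begin{thm}\label{known}
\begin{enumerate}
\item {\rm(Fujita \cite[Theorem 1.5]{Fb})} The pair $(X,\Delta)$ is K-semistable $($resp., uniformly K-stable$)$ if and only if the infimum of $\hat\beta$ over the plt-type divisors is nonnegative $($resp., positive$)$.
\item {\rm(Liu--Xu--Zhuang \cite[Theorem 1.2]{LXZ})} If $\delta<(n+1)/n$, then $\delta$ is rational and a minimizer exists.
\end{enumerate}
\end{thm}

It is also known that one may restrict the test to lc places of bounded complements \cite{BLX}, or of plt complements \cite{Zhou}. These statements do not bound $A(F)$. Our main result does.

\begin{thm}[Main Theorem]\label{main}
There is a constant $C_n$, depending only on $n$, with the following property. Put
\[
B_{\rm plt}:=(5n)^{3n^2}\alpha^{1-n^2}\,b^{1-n}V^{2-n},\qquad
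B:=\max\{n,\ C_n\,b^{1-n}V^{2-n}\}.
\]
\begin{enumerate}
\item The following are equivalent:
\begin{enumerate}
\item[(i)] $(X,\Delta)$ is K-semistable.
\item[(ii)] $\hat\beta(F)\geq0$ for every plt-type $F$ with $A(F)\leq B_{\rm plt}$.
\item[(iii)] $\hat\beta(F)\geq0$ for every prime divisor $F$ over $X$ with $A(F)\leq B$.
\end{enumerate}
\item The following are equivalent:
\begin{enumerate}
\item[(i)] $(X,\Delta)$ is uniformly K-stable.
\item[(ii)] $\hat\beta(F)>0$ for every plt-type $F$ with $A(F)\leq B_{\rm plt}$.
\item[(iii)] $\hat\beta(F)>0$ for every prime divisor $F$ over $X$ with $A(F)\leq B$.
\end{enumerate}
\end{enumerate}
\end{thm}

The conditions (ii) come from a quantitative form of Theorem \ref{known} (2), valid in its whole range.

\begin{thm}\label{min}
Assume that $\delta<(n+1)/n$, and put $a:=\min\{\frac{\delta}{n+1},1-\frac{n\delta}{n+1}\}$. Then there is a plt-type minimizer $F$ with
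\[
A(F)\leq(5n)^{2n(n-1)}a^{1-n^2}\,b^{1-n}V^{2-n}.
\]
\end{thm}

The order $b^{1-n}V^{2-n}$ is optimal, jointly in $b$ and $V$.

\begin{thm}\label{sharp}
\begin{enumerate}
\item Let $k\geq3$ and $d\geq1$ be integers, $b:=1/(8k)$ and $V:=((n+1)/2)^n/d$. There are two log Fano pairs with these invariants, one with $\delta=1$ and one with $\delta<1$, over which every $F$ with $\hat\beta(F)\leq0$ has $A(F)\geq8^{-n}b^{1-n}V^{2-n}$.
\item For $n\geq3$ there are log Fano pairs with $\Delta=0$, $\delta=1$ and $V$ arbitrarily small, over which every $F$ with $\hat\beta(F)\leq0$ has $A(F)\geq V^{2-n}$.
\end{enumerate}
\end{thm}

\begin{remark}
\begin{enumerate}
\item The bounds involve neither the Cartier index of $L$ nor the denominators of $\Delta$. For klt del Pezzo surfaces, $B$ is an absolute constant.
\item A K-semistable pair has $\alpha\geq1/(n+1)$ by \eqref{St}. Thus the factor $\alpha^{1-n^2}$ matters only for very unstable pairs. We have not been able to remove it from $B_{\rm plt}$: for $\alpha<1/(12(n+1))$, we do not know whether the destabilizing divisor with $A(F)\leq B$ can be chosen plt-type. Also, $C_n$ comes from \cite{HMX} and is not explicit.
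\end{enumerate}
\end{remark}

As a consequence, the constant $\varepsilon$ of \cite[Theorem 1.5]{Fb} can be written down. We do not claim that this value is optimal.

\begin{corollary}\label{gap}
Let $r$ be a positive integer with $r\Delta$ integral. Then $(X,\Delta)$ is uniformly K-stable if and only if every prime divisor $F$ over $X$ satisfies
\[
\hat\beta(F)\geq r^{-2n}\exp\left(-(5n)^{3n}/V\right).
\]
\end{corollary}

In Section \ref{sec2} we construct sections of $mL$ with $m$ of order $1/(bV)$. In Section \ref{sec3} we use them to show that a maximal torus of $\Aut(X,\Delta)$ has invariants of small degree, and we bound the log discrepancies of the facet normals of its weight polytope. In Section \ref{sec4} we find a minimizer which degenerates to such a facet normal. Section \ref{sec5} treats very unstable pairs and completes the proof of Theorem \ref{main}. Corollary \ref{gap} and Theorem \ref{sharp} are proved in Section \ref{sec6}.

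\section{Sections of small degree}\label{sec2}

We identify a prime divisor $F$ over $X$ with the valuation $v=\ord_F$ of $K:=\Bbbk(X)$. Fix a nonzero rational $n$-form $\omega$ and put $K_X:=\dv\omega$. Then $L$ is an actual $\Q$-divisor, and
\begin{equation}\label{A}
A(v)=1+v(\omega)+v(L),
\end{equation}
where $v(\omega)$ is the order of $\omega$ along $F$. Let $\Sigma$ be the reduced divisor $\Supp\Delta$. For an integer $j\geq0$ and $g\in K^\times$, put
\[
[g]_j:=\dv g+jL,\qquad W_j:=\{g\mid[g]_j\geq0\}\cup\{0\},\qquad
\bs_j(v):=\min_{0\neq g\in W_j}v([g]_j).
\]
The divisor $[g]_j$ is $\Q$-Cartier, and it is integral outside $\Sigma$. We write $E_x$ for the exceptional divisor of the blowup of a smooth closed point $x\in X$.

\begin{lemma}\label{height}
Let $\pi\colon Y\to X$ be a resolution and $F$ a prime divisor on $Y$. Let $N_1,\dots,N_{n-1}$ be nef $\Q$-divisors such that each $d\pi^*L-N_i$ is pseudo-effective. Then $\tau(F)\,(N_1\cdots N_{n-1}\cdot F)\leq d^{n-1}V$.
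\end{lemma}

\begin{proof}
Since $\pi^*L-\tau(F)F$ is pseudo-effective, the left side is at most $(N_1\cdots N_{n-1}\cdot\pi^*L)$. Now replace the $N_i$ by $d\pi^*L$ one at a time.
\end{proof}

\begin{lemma}\label{bir}
Assume that $\tau(E_x)\leq n/a$ for some smooth point $x$ and some $a\in(0,1]$. Then there is a positive integer $m_0\leq 9\,n!\,n^n/(ba^nV)$ with the following properties.
\begin{enumerate}
\item For each $j\geq m_0$, the functions $g$ with $[g]_j\geq\Sigma$ define a birational map.
\item Given $v$ and an effective $D\sim_\Q L$, there is a nonzero $g\in W_{2m_0}$ with $v([g]_{2m_0})\geq m_0v(D)-A(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may enlarge $\Bbbk$ and assume that it is uncountable. Let $\epsilon$ be the Seshadri constant of $L$ at a very general point $y$. By Ambro--Ito \cite[Theorem 0.3]{AI}, $V\leq n!\,\epsilon\,\tau(E_y)^{n-1}$. Moreover $V^{1/n}\leq\tau(E_y)\leq\tau(E_x)\leq n/a$. Hence $t:=\lfloor2n/\epsilon\rfloor+1$ is at most $3\,n!\,n^n/(a^nV)$. Put $m_0:=\lfloor3t/b\rfloor$.

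Let $\pi\colon Y\to X$ be a resolution. Then $K_Y+(2n/\epsilon)\pi^*L$ is pseudo-effective. Otherwise it is negative on a covering family of curves $C$ by \cite{BDPP}, and \cite[Theorem 5]{MM} gives a curve through a very general point of $L$-degree at most $2n(\pi^*L\cdot C)/(-K_Y\cdot C)<\epsilon$, which is absurd. Therefore $K_X+tL=(t-1)L-\Delta$ is $\Q$-linearly equivalent to an effective divisor, and so is $(t/b)L-\Sigma$. For $j\geq m_0$ we have $j+1-t\geq2t/b$. So there is $G_j\geq2\Sigma$ with $G_j\sim_\Q(j+1-t)L$.

Let $N\sim_\Q tL$, and let $\pi$ be a log resolution of $(X,N)$. Since $t\epsilon>2n$, the divisor $\pi^*N-nE_y-nE_{y'}$ is nef and big on the blowup of two very general points. By Kawamata--Viehweg vanishing, $|K_Y+\lceil\pi^*N\rceil|$ separates these points, so it is birational. For $N=(j+1)L-G_j$ we have
\[
K_X+\lceil N\rceil\leq K_X+(j+1)L-\Sigma\leq jL-\Sigma,
\]
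which proves (1). For (2), take $N=(2m_0+1)L-G_{m_0}-m_0D$, and take $Y$ containing $v$. A nonzero section $g$ of $K_Y+\lceil\pi^*N\rceil$ lies in $W_{2m_0}$ for the same reason. It satisfies $v(g)+v(\omega)+v(N)+1>0$, and \eqref{A} gives (2).
\end{proof}

Keep the assumption of Lemma \ref{bir}. Choose $s_0,\dots,s_n$ with $[s_i]_{m_0}\geq\Sigma$ such that the functions $z_i:=s_i/s_0$, $1\le i\le n$, are algebraically independent. Replacing $\omega$ by $f\omega$ multiplies $W_j$ by $f^j$, and changes neither the $z_i$ nor the divisors of sections. So we may assume that
\[
\omega=\dlog z_1\wedge\dots\wedge\dlog z_n.
\]
Put $s:=s_0\cdots s_n$, $k:=(n+1)m_0$, $m_1:=2k-1$ and $P:=[s]_k$. Since $P\geq\Sigma$, all nonzero coefficients of $P$ are at least $1$. The poles of $\omega$ are simple and lie in $\Supp P$. Hence
\begin{equation}\label{H}
[s]_{k-1}=K_X+\Delta+P\geq0,\qquad H:=[s^2]_{m_1}=K_X+\Delta+2P\geq P.
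\end{equation}

The single divisor $H$ bounds all the base ideals. The proof is modelled on the use of Jacobians as test elements (see \cite{Tak}).

\begin{proposition}\label{base}
We have $\bs_m(v)\leq v(H)$ for all $m\geq m_0+m_1$ and all $v$.
\end{proposition}

\begin{proof}
Permuting the $s_i$ changes $\omega$ only by a sign, so we may assume that $v(z_i)\geq0$ for all $i$. Put $l:=m-m_1$. Take $q$ with $qL$ Cartier and free, $\sigma\in W_q$ with $v([\sigma]_q)=0$, and $0\neq\sigma'\in W_l$. Put $c:=v([\sigma']_l)$.

Spread out these data, together with a resolution containing $v$. Pass to a general geometric closed fibre, of large characteristic $p\equiv1\pmod q$. Normality, the coefficients of the divisors above, and the number $\bs_m(v)$ are preserved. The last is determined by the dimensions of finitely many spaces of sections.

The function $f:=\sigma^{l(p-1)/q}\sigma'$ lies in $W_{pl}$, and $v([f]_{pl})=c$. Since $\omega\neq0$, the $z_i$ form a $p$-basis, so
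\[
f=\sum_{u\in\{0,\dots,p-1\}^n}z^uf_u^p.
\]
The Cartier operator $C$ sends $z^{-u}f\omega$ to $f_u\omega$. It is $p^{-1}$-linear and preserves regular forms. So $1+E(C\eta)\geq(1+E(\eta))/p$ for every $n$-form $\eta$ and every prime divisor $E$ on $X$. As $E(z^{-u})\geq-pE(P)$, we get, whenever $f_u\ne0$,
\[
E([f_u]_l)+E(\omega)+E(P)+1\geq\frac{1+E(\omega)}p\geq0.
\]
If $E\subset\Supp P$, then $E(P)\geq1$, and hence $E([f_u]_l+H)\geq0$. Otherwise the left side is an integer and the middle term is positive, and the same conclusion follows. Thus $s^2f_u\in W_m$ for every $u$.

For some $u$ we have $pv(f_u)\leq v(z^uf_u^p)\leq v(f)$. Therefore $\bs_m(v)\leq v(H)+c/p$. Let $p\to\infty$.
\end{proof}

\section{Maximal tori}\label{sec3}

In this section $a\in(0,1]$ is a rational number with $\alpha\geq a$, $T$ is a maximal torus of $\Aut(X,\Delta)$, and
\[
d:=\frac{(5n)^{2n}}{b\,a^{n+1}V}.
\]
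We say that $g\in K^\times$ has \emph{degree at most $d$} if there is an effective $G\sim_\Q dL$ with $G+\dv g\geq0$.

\begin{thm}\label{torus}
The field $K^T$ has a transcendence basis over $\Bbbk$ consisting of functions of degree at most $d$.
\end{thm}

\begin{proof}
For general $x$ we have $\tau(E_x)\leq n/a$, so Section \ref{sec2} applies. We start with a $T$-invariant form and choose the $s_i$ to be $T$-eigenvectors. Then the normalized form $\omega$ is also $T$-invariant, and each $W_j$ is a $T$-module. Put $m:=\lceil2m_1/a\rceil$. Then
\begin{equation}\label{md}
(2n+3)m\leq\frac{54(2n+3)(n+1)\,n!\,n^n}{ba^{n+1}V}\leq d.
\end{equation}
For $m_1\leq j\leq m$, choose a finite set $\sB_j$ of $T$-eigenvectors spanning $W_j$. We require that $s^2\in\sB_{m_1}$, that $s^4\in\sB_{2m_1}$, and that consecutive sets meet. This is possible because $0\neq sW_{j+1-k}\subset W_j\cap W_{j+1}$ by \eqref{H}.

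Let $g_1,\dots,g_N$ consist of $z_1,\dots,z_n$, followed by all quotients of two elements of the same $\sB_j$. These eigenfunctions generate $K$. Let $U_0\subset\G^N$ be the closure of the image of $X$ under $(g_1,\dots,g_N)$. Then $T$ is a subtorus of $\G^N$ preserving $U_0$. Write
\begin{equation}\label{gauss}
\dlog g_i=\sum_{j=1}^nh_{ij}\dlog z_j,\qquad h_{ij}\in K^T.
\end{equation}
Each nonzero $h_{ij}$ has degree at most $d$. Indeed, let $g_i=g/g'$ with $g,g'\in\sB_l$. The form $h_{ij}\omega$ is obtained from $\omega$ by replacing $\dlog z_j$ with $\dlog g_i$. Its poles are therefore simple and lie in $Q:=P+[g]_l+[g']_l$. So $G:=K_X+\Delta+Q$ and $G+\dv h_{ij}$ are effective, and $G\sim_\Q(k+2l-1)L$ with $k+2l-1\leq d$ by \eqref{md}.

It remains to show that $K^T$ is algebraic over $K':=\Bbbk(h_{ij})$. Suppose not. The field $K^T$ is generated by the invariant monomials in the $g_i$, so one such monomial $g^u$ is transcendental over $K'$. Choose a divisorial valuation $w$ of $K$, trivial on $K'$, with $w(g^u)\neq0$. Put $\lambda:=(w(g_i))_i\in\Z^N$.

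As in Rosenlicht's argument \cite{Ros}, we take residues of \eqref{gauss} along $w$. This gives $\lambda_i=\sum_jh_{ij}\lambda_j$ in $K'$. The relations \eqref{gauss} span the conormal space of $U_0$ at its generic point. Hence the invariant vector field $\lambda$ is tangent to $U_0$, and the torus $T'\subset\G^N$ generated by $T$ and $\lambda$ preserves $U_0$. It acts faithfully on $K$, and it is larger than $T$ because it moves $g^u$. The next claim thus contradicts the maximality of $T$.

\begin{claim}\label{regular}
The torus $T'$ acts regularly on $X$ and preserves $\Delta$.
\end{claim}

\begin{proof}[Proof of Claim \ref{regular}]
The union of the $\sB_j$ lies in one coset of the multiplicative group generated by the $g_i$. This coset contains $s^2$ and $s^4$, so it is the group itself. Hence every element of every $\sB_j$ is a $T'$-eigenfunction and a unit on $U_0$. The form $\omega$ is $T'$-invariant. By \eqref{A}, the function
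\[
A'(v):=A(v)-\frac{\bs_m(v)}m=1+v(\omega)-\frac1m\min_{g\in\sB_m}v(g)
\]
is $T'$-invariant. By Proposition \ref{base}, $\bs_m(v)\leq m_1\tau(v)\leq mA(v)/2$. So $A'>0$.

Let $U$ be the smooth locus of $U_0$. Take a smooth projective compactification of $U$ on which $W_m$ defines a morphism. There $A'$ is the log discrepancy function of a klt sub-pair. By \cite[Proposition 2.36]{KM}, the set
\[
\mathcal S:=\{v\mid A'(v)\leq1,\ v\text{ is not a divisor on }U\}
\]
is finite. The divisible group $T'(\Bbbk)$ permutes $\mathcal S$, so it fixes every element. A prime divisor on $X$ has $A'\leq A\leq1$, so it is a divisor on $U$ or belongs to $\mathcal S$.

If $v$ is a divisor on $U$, then Proposition \ref{base} reads
\[
0\leq mv(L)=\bs_m(v)\leq v(H)=m_1v(L).
\]
Hence $v(L)=0$. It follows that, for all $j$,
\[
W_j=\{g\in\sO(U)\mid v(g)\geq-jv(L)\text{ for all }v\in\mathcal S\}.
\]
This is a $T'$-submodule of $\sO(U)$. Thus $T'$ acts on $X=\operatorname{Proj}\bigoplus_jW_j$. For sufficiently divisible $j$ we have $jL=-\min_{0\ne g\in W_j}\dv g$. So $T'$ preserves $L$, and hence it preserves $\Delta=-L-\dv\omega$.
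\end{proof}

This proves Theorem \ref{torus}.
\end{proof}

Take $q$ with $qL$ very ample, and let $P_T$ be the convex hull of the weights of $T$ on $W_q$. It has dimension $\dim T$. A primitive one-parameter subgroup $\xi$ of $T$ defines a prime divisor $F_\xi$ over $X$: the value of $g\in W_j$ is the lowest $\xi$-weight occurring in $g$. We call $\xi$ \emph{extremal} if it attains its minimum on $P_T$ along a facet. A \emph{complement} is an effective $\Gamma\sim_\Q L$ with $(X,\Delta+\Gamma)$ lc.

\begin{proposition}\label{facet}
Assume that $\xi$ is extremal and that $F_\xi$ is an lc place of a $\xi$-invariant complement $\Gamma$. Then $A(F_\xi)\leq d^{n-1}V$.
\end{proposition}

\begin{proof}
Put $A:=A(F_\xi)$, $\rho:=\dim T$ and $e:=n-\rho$. Let $g_1,\dots,g_e$ be a transcendence basis as in Theorem \ref{torus}, with divisors $G_i\sim_\Q dL$. The possible choices of a fixed multiple of $G_i$ form a $T$-stable linear system, so we may take $G_i$ to be $T$-invariant.

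Assume first that $\rho=1$. Take a resolution containing $F_\xi$ on which the $g_i$ are morphisms to $\pr^1$, and let $N_i$ be their polar divisors. The valuation $F_\xi$ is trivial on $K^T$, so $(N_1\cdots N_{n-1}\cdot F_\xi)\geq1$. By Lemma \ref{height}, $A=F_\xi(\Gamma)\leq\tau(F_\xi)\leq d^{n-1}V$.

Now assume that $\rho\geq2$. We count functions on a slice, in the spirit of the upper bound for local volumes in \cite{LiuXu}. Choose eigenvectors $y_1,\dots,y_\rho\in W_q$ whose weights are affinely independent and lie on the facet. Let $\Omega$ be the complement of $\bigcup_i\Supp[y_i]_q$. It is affine, it meets the center of $F_\xi$, and $\xi$ grades $\sO(\Omega)$ in nonnegative degrees. The map
\[
(y_2/y_1,\dots,y_\rho/y_1)\colon\Omega\to\G^{\rho-1}
\]
is $T$-equivariant. On the target, $T$ acts transitively and $\xi$ acts trivially.

Let $Y$ be a component of a general fibre. Then $(Y,\Delta|_Y)$ is klt of dimension $e+1$, and we write $A_Y$ for its log discrepancy. Since $T\cdot Y$ is dense, $\xi$ acts faithfully on $Y$, and the $g_i|_Y$ are algebraically independent. We use three kinds of homogeneous regular functions on $Y$. Let $w$ be any prime divisor over $Y$.
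\begin{itemize}
\item Write $j\Gamma|_\Omega=\dv f$ with $f$ homogeneous. Its degree is $N:=jA$. As $(Y,(\Delta+\Gamma)|_Y)$ is lc, $w(f)\leq(N/A)A_Y(w)$.
\item Choose nonzero homogeneous $f_1,\dots,f_N$ whose degrees represent all classes modulo $N$. There is a constant $c$ with $w(f_\nu)\leq cA_Y(w)$ for all $\nu$ and $w$.
\item For sufficiently divisible $l$, write $l\sum_iG_i|_\Omega=\dv\gamma$ with $\gamma$ a $T$-eigenfunction. Let $\Phi\neq0$ be a polynomial of degree less than $l$ in each of $e$ variables. The divisor of $\gamma\Phi(g)$ on $\Omega$ extends to an effective $T$-invariant divisor $\sim_\Q eldL$. Since $\alpha\geq a$ and all fibres are $T$-translates of each other, $w(\gamma\Phi(g))\leq(eld/a)A_Y(w)$.
\end{itemize}
Put $\mu:=ld/a$. Let $\mathcal V\subset\sO(Y)$ be the span of the products $f^if_\nu\gamma\Phi(g)$ with $0\leq i<\mu A/N$. Distinct pairs $(i,\nu)$ give distinct degrees. Hence
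\[
\dim\mathcal V\geq\mu Al^e=A(a/d)^e\mu^{e+1},
\]
and each nonzero homogeneous element of $\mathcal V$ is a single such product. Its log canonical threshold on $(Y,\Delta|_Y)$ is therefore at least $((e+1)\mu+c)^{-1}$.

Fix a smooth point $y\in Y$. Let $0\ne h\in\mathcal V$ have top homogeneous part $h^+\in\mathcal V$, of degree $i$. The functions $h_t(y'):=t^ih(t^{-1}\cdot y')$ form a family over $\mathbb A^1$ with $h_0=h^+$. For $t\neq0$ the multiplicity of $h_t$ at $t\cdot y$ is $\mult_yh$. The points $t\cdot y$ have a limit in $Y$ as $t\to0$, because the grading is nonnegative. By lower semicontinuity, the log canonical threshold of $h^+$ is at most $(e+1)/\mult_yh$. Thus $\mult_yh\leq(e+1)^2\mu+(e+1)c$ for all nonzero $h\in\mathcal V$, and so
\[
\dim\mathcal V\leq\left((e+1)^2\mu+(e+1)c+1\right)^{e+1}.
\]
Let $l\to\infty$. Since $e\leq n-2$, and $d\geq1$ by \eqref{md}, we get
\[
A\leq(e+1)^{2(e+1)}(d/a)^e\leq n^{2n}(d/a)^{n-2}\leq d^{n-1}V.\qedhere
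\]
\end{proof}

\section{Plt blowups}\label{sec4}

In this section $\delta<(n+1)/n$, and $a$ is as in Theorem \ref{min}. For $q$ with $qL$ Cartier, put $R:=\bigoplus_jR_j$, where $R_j:=W_{jq}$.

\begin{thm}[{\cite[Lemma 3.1, Theorems 4.2 and 5.1]{LXZ}}]\label{lxz}
Let $F$ be a minimizer.
\begin{enumerate}
\item The ring $\gr_FR$ is finitely generated, and $F$ induces a special test configuration $(\mathcal X,\mathcal D)$. Its central fibre $(X_0,\Delta_0)$ is a log Fano pair with $X_0=\operatorname{Proj}\gr_FR$.
\item For every $a'\in(0,a)$ and every effective $D\sim_\Q L$, there is a complement $\Gamma\geq a'D$ having $F$ as an lc place.
\end{enumerate}
\end{thm}

The grading by the values of $F$ gives a primitive one-parameter subgroup $\xi$ of $\Aut(X_0,\Delta_0)$. We also use the following fact \cite[Sections 5 and 6]{Fa}. If a divisorial valuation $v$ induces a special test configuration, then $\beta(v)$ equals its Futaki invariant. This is the value, on the induced action, of the Futaki character of the central fibre. That character is linear on each torus.

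\begin{lemma}\label{central}
Let $F$ be a minimizer. Then $(X_0,\Delta_0)$ has volume $V$, coefficients at least $b$, and alpha invariant at least $a$. Moreover $A(F_\xi)=A(F)$, $S(F_\xi)=S(F)$, and $F_\xi$ is an lc place of a $\xi$-invariant complement.
\end{lemma}

\begin{proof}
The statements on the volume and the coefficients are clear. The filtrations defined by $F$ and $F_\xi$ have the same graded ring. So $F$ and $F_\xi$ have the same $S$ and the same Futaki invariant, and hence the same $A$.

Let $\Gamma$ be a complement having $F$ as an lc place, and let $\mathcal G$ be the closure of $\Gamma\times\G$ in $\mathcal X$. The divisor $X_0$ is monomial of weights $(1,1)$ along $F\times\mathbb A^1$ and $X\times\{0\}$. So it is an lc place of $(X,\Delta+\Gamma)\times(\mathbb A^1,\{0\})$, and $(\mathcal X,\mathcal D+\mathcal G+X_0)$ is crepant birational to this lc pair. By adjunction, the limit $\Gamma_0$ is a $\xi$-invariant complement of $(X_0,\Delta_0)$. It satisfies $F_\xi(\Gamma_0)=F(\Gamma)=A(F_\xi)$.

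Every $\xi$-invariant effective $D_0\sim_\Q-(K_{X_0}+\Delta_0)$ is the limit of some $D$. By Theorem \ref{lxz} (2) and the preceding paragraph, its log canonical threshold is at least $a$. An arbitrary $D_0$ degenerates under $\xi$ to an invariant one, so it satisfies the same bound.
\end{proof}

Next we choose the minimizer. We vary it inside a Gr\"obner cone, a method used in \cite{LiXu,LXZ}.

\begin{proposition}\label{extremal}
There is a minimizer $F$ such that $\xi$ is extremal for a maximal torus of $\Aut(X_0,\Delta_0)$.
\end{proposition}

\begin{proof}
Fix $q$ such that $\gr_FR$ is generated in degree one for some minimizer $F$. Let $\mathcal M$ be the set of positive rational multiples of all minimizers with this property. For $v\in\mathcal M$, take a basis $x_1,\dots,x_N$ of $R_1$ which induces a basis of $\gr_vR_1$. Its \emph{weight vector} is $(v([x_i]_q))_i$, and we denote it by $\xi$ as well. Put
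\[
\Lambda:=\Bigl\{\eta\in\R^N\Bigm|\min_i\eta_i=0,\ \sum_i\eta_i=1\Bigr\}.
\]
Let $\Xi\neq\emptyset$ be the set of weight vectors lying in $\Lambda$, for all $v\in\mathcal M$ and all such bases.

A basis gives a presentation $R=\Bbbk[x]/I$ with $\gr_vR=\Bbbk[x]/\ini_\xi I$, where initial forms are those of lowest weight. Let $I_\nu\supset I$ be the ideals of the components of $\Delta$.

\begin{claim}\label{move}
Let $\xi\in\Xi$, with a basis as above, and let $\sC\subset\Lambda$ be a relatively open rational polytope containing $\xi$. Assume that, for every $\eta\in\sC$, we have $\ini_\eta I=\ini_\xi I$, and $\ini_\eta I_\nu$ defines the same cycle as $\ini_\xi I_\nu$ for each $\nu$. Then $\overline\sC\cap\Q^N\subset\Xi$.
\end{claim}

\begin{proof}[Proof of Claim \ref{move}]
Choose monomials $x^u$ forming a basis of $\Bbbk[x]/\ini_\xi I$. They also form a basis of $R$. For $\eta\in\overline\sC$, define a function on $R$ by
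\[
\hat v_\eta\Bigl(\sum c_ux^u\Bigr):=\min\{\langle u,\eta\rangle\mid c_u\neq0\}.
\]
For $\eta\in\sC$, this is the order function of the filtration with weights $\eta$. Its graded ring is the domain $\Bbbk[x]/\ini_\xi I$, so $\hat v_\eta$ is a valuation. By continuity, the same holds for $\eta\in\overline\sC$.

Let $v_\eta$ be the induced valuation of $K$. It is nontrivial, and $v_\eta([g]_{jq})=\hat v_\eta(g)$ for $g\in R_j$, since $\min_i\eta_i=0$. Its graded ring is generated by the $x_i$ and has dimension $n+1$. So, for rational $\eta$, the residue field of $v_\eta$ has transcendence degree $n-1$, and $v_\eta$ is divisorial.

The number $S(v_\eta)$ is the limit, as $j\to\infty$, of the average of $\langle u,\eta\rangle/(jq)$ over the basis monomials of degree $j$. So it is affine on $\overline\sC\cap\Q^N$. For $\eta\in\sC\cap\Q^N$, the test configuration induced by a multiple of $v_\eta$ has central fibre $(X_0,\Delta_0)$, and hence is special. So $\beta(v_\eta)$ is affine on $\sC\cap\Q^N$.

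Thus $A(v_\eta)-\delta S(v_\eta)$ is affine and nonnegative on $\sC\cap\Q^N$, and it vanishes at the interior point $\xi$. It therefore vanishes identically. As $A$ is lower semicontinuous \cite[Lemma 5.7]{JM}, we get $A(v_\eta)\leq\delta S(v_\eta)$ on $\overline\sC\cap\Q^N$. Hence these $v_\eta$ belong to $\mathcal M$.
\end{proof}

The Hilbert functions of $\ini_\eta I$ and $\ini_\eta I_\nu$ depend neither on the basis nor on $\eta$. So all these ideals are generated in degrees at most some fixed $J$. Consider the hyperplanes $\langle u-u',\eta\rangle=0$, where $x^u\ne x^{u'}$ are monomials of the same degree at most $J$. They cut $\Lambda$ into finitely many relatively open rational polytopes. On each of them the initial ideals, for a given basis, are constant. By Claim \ref{move}, $\Xi$ is the set of rational points of a finite union of closed rational polytopes. Hence the strictly convex function $\sum_i\eta_i^2$ attains its maximum on $\Xi$ at some point $\xi$.

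Let $F$ be a corresponding minimizer, and let $T$ be a maximal torus of $\Aut(X_0,\Delta_0)$ containing the induced one-parameter subgroup. By flatness and Kawamata--Viehweg vanishing, $\gr_FR_1=H^0(X_0,\sO(1))$. So we may take the $x_i$ to lift a basis of $T$-eigenvectors.

Suppose that the face of $P_T$ on which $\xi$ is minimal is not a facet. Then there is a rational cocharacter $\zeta$ of $T$ which is constant on this face and not proportional to $\xi$. Identify $\zeta$ with the vector of its weights on the $x_i$, minus that constant. After subtracting a multiple of $\xi$, we have $\sum_i\zeta_i=0$ and $\zeta\neq0$. For small $|t|$ we then have $\xi+t\zeta\in\Lambda$, and $\ini_{\xi+t\zeta}=\ini_{t\zeta}\circ\ini_\xi$ on $I$ and the $I_\nu$ \cite[Proposition 1.13]{Stu}. The torus $T$ preserves $X_0$ and each component of $\Delta_0$. So Claim \ref{move} gives $\xi\pm t\zeta\in\Xi$ for small rational $t>0$. This contradicts the choice of $\xi$.
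\end{proof}

\begin{proof}[Proof of Theorem \ref{min}]
Take $F$ as in Proposition \ref{extremal}. By Lemma \ref{central}, Proposition \ref{facet} applies to $(X_0,\Delta_0)$. Hence
\[
A(F)=A(F_\xi)\leq d^{n-1}V=(5n)^{2n(n-1)}a^{1-n^2}b^{1-n}V^{2-n}.
\]
By Theorem \ref{lxz} (1), $F$ is dreamy, and hence primitive \cite[Remark 1.3]{Fb}. If a primitive divisor is not plt-type, then some divisor has strictly smaller $\hat\beta$ \cite[Corollary 3.2]{Fb}. So the minimizer $F$ is plt-type.
\end{proof}

\section{Small alpha invariants}\label{sec5}

When $\alpha$ is small, we look for a destabilizing divisor on a log canonical model of small degree.

\begin{thm}\label{small}
There is a constant $C'_n$, depending only on $n$, with the following property. If $\alpha<1/(12(n+1))$, then some prime divisor $F$ over $X$ has $\hat\beta(F)<0$ and $A(F)\leq\max\{n,C'_nb^{1-n}V^{2-n}\}$.
\end{thm}

\begin{proof}
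Let $x$ be a general point, so that $A(E_x)=n$. We may assume that $\hat\beta(E_x)\geq0$. Then $\tau(E_x)\leq n(n+1)$ by \eqref{St}, and Section \ref{sec2} applies with $a=1/(n+1)$. Put $\theta:=1/(2(n+1))$ and $m:=12(n+1)m_1$, so that $m_1/m=\theta/6$.

Take $v_0$ with $\tau(v_0)>12(n+1)A(v_0)$, and an effective $D\sim_\Q L$ with $v_0(D)\geq5\tau(v_0)/6$. Lemma \ref{bir} (2) gives $g\in W_{2m_0}$ with $v_0([g]_{2m_0})\geq2m_0\tau(v_0)/3$. Let $g'\in W_m$ be general. By Bertini's theorem on a log resolution, and by Proposition \ref{base},
\[
v([g']_m)\leq\bs_m(v)+A(v)\leq v(H)+A(v)\quad\text{for all }v.
\]
Consider the divisor, not necessarily effective,
\[
\Theta:=\theta\,\frac{[g]_{2m_0}}{2m_0}+\Bigl(1-\frac{5\theta}6\Bigr)\frac{[g']_m}m-\frac Hm\sim_\Q L.
\]
We have $v_0(\Theta)\geq\theta\tau(v_0)/6>A(v_0)$, so the sub-pair $(X,\Delta+\Theta)$ is not lc. On the other hand, for every $v$,
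\[
v(\Theta)\leq\theta\tau(v)+\frac{A(v)}m\leq\frac{S(v)+A(v)}2.
\]
Therefore
\begin{equation}\label{destab}
v(\Theta)>A(v)\quad\Longrightarrow\quad\hat\beta(v)<0.
\end{equation}

Put $h:=s^2gg'$, $m':=m_1+2m_0+m$ and $Q:=[h]_{m'}\geq H$. The affine variety $U:=X\setminus\Supp Q$ is disjoint from the supports of $\Delta$ and $\Theta$. Let $Z$ be the normalization of the image of the birational map given by $W_{2m'}$. Let $M$ be the ample and free Cartier divisor on $Z$ cut out by $h^2$. Then $v(M)=2v(Q)-\bs_{2m'}(v)$, so Proposition \ref{base} gives
\[
v(Q)\leq v(M)\leq2v(Q)\quad\text{for all }v.
\]
Thus the same divisorial valuations have centers on the normal affine varieties $U$ and $Z\setminus\Supp M$. These two varieties are therefore equal.

It follows that the crepant transform $\Theta_Z$ of $\Delta+\Theta$ is supported in $M$, with $K_Z+\Theta_Z\sim_\Q0$. For $j\gg0$, the divisor $\Theta_Z+jM$ is at least $M_{\rm red}$, has the same support, and $K_Z+\Theta_Z+jM$ is $\Q$-Cartier. Under these conditions, Fujino--Hashizume \cite[Theorem 1.1]{FH} provide a projective birational morphism $Y\to Z$ with $(Y,B_Y)$ lc and $K_Y+B_Y$ ample over $Z$. Here $B_Y$ is the strict transform of $M_{\rm red}$ plus the reduced exceptional divisor.

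The crepant transform $(Y,\Theta_Y)$ is not lc, so $\Theta_Y\not\leq B_Y$. As $\Theta_Y$ is supported in $B_Y$, some component $F$ of $B_Y$ has coefficient greater than $1$ in $\Theta_Y$. By \eqref{destab}, $\hat\beta(F)<0$.

We now bound $\tau(F)$. The $(K_Y+B_Y)$-negative extremal rays have length at most $2n$ \cite[Theorem 1.1]{Fn}, and they are not contracted over $Z$. So $N:=K_Y+B_Y+(2n+1)M$ is ample. Replace $(2n+1)M$ by a sum of general members of $|M|$ and apply adjunction. On the normalization of $F$, this exhibits $N$ as the log canonical class of an lc pair with coefficients in $\{1-1/i\mid i\geq1\}\cup\{1\}$. By \cite[Theorem 1.3]{HMX}, the positive volumes of such pairs are bounded below in terms of $n$. Hence $(N^{\cdot n-1}\cdot F)\geq c_n>0$.

Take $K_Y=\dv\omega$. For a prime divisor $E$ on $X$,
\[
E(N)=1+E(\omega)-A_{(Y,B_Y)}(E)+(2n+1)E(M).
\]
This equals $E(\omega)$ if $E$ meets $U$. Otherwise $E(Q)\geq1$, and it is at most $E(\omega)+(4n+3)E(Q)$. So the trace of $N$ on $X$ is at most $(4n+3)Q-L$. Since $N$ is nef, the negativity lemma gives the same inequality between the pullbacks to a common resolution. By Lemma \ref{height},
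\[
A(F)<S(F)\leq\tau(F)\leq c_n^{-1}\bigl((4n+3)m'\bigr)^{n-1}V.
\]
Finally, $m'bV$ is bounded in terms of $n$ by Lemma \ref{bir}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In both parts, (i) implies (ii) and (iii). Suppose that (i) fails, so that $\delta<1$ in part (1) and $\delta\leq1$ in part (2). By \eqref{St}, $a=\delta/(n+1)\geq\alpha/n$. Theorem \ref{min} gives a plt-type $F$ with $\hat\beta(F)=1-1/\delta$ and $A(F)\leq B_{\rm plt}$. So (ii) fails. Put
\[
C_n:=\max\{C'_n,\ (5n)^{3n^2}(12(n+1))^{n^2-1}\}.
\]
If $\alpha\geq1/(12(n+1))$, then the same $F$ violates (iii). Otherwise (iii) fails by Theorem \ref{small}.
\end{proof}

\section{Applications and examples}\label{sec6}

\subsection{The constant of uniform K-stability}

\begin{proof}[Proof of Corollary \ref{gap}]
Sufficiency is clear. Assume that $\delta>1$. We must bound $\inf\hat\beta=1-1/\delta$ from below. For general $x$ we have $V\leq\tau(E_x)^n\leq(n(n+1))^n$. So the asserted bound is less than $1/(2n+1)$, and we may assume that $\delta<1+1/(2n)$. Then $a\geq1/(2(n+1))$. Theorem \ref{min}, with $b=1/r$, gives a minimizer $F$ with $A(F)\leq(5n)^{3n^2}r^{n-1}V^{2-n}$.

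Let $w$ be a valuation centered at a closed point of $X_0$. Counting sections and using Lemma \ref{central}, we get $V\leq\tau(w)^n\vol(w)\leq a^{-n}A(w)^n\vol(w)$. So the local volumes of $(X_0,\Delta_0)$ are at least $a^nV$. By \cite[Corollary 1.4]{XZ}, the local index of a $\Q$-Cartier Weil divisor is at most $n^n$ divided by the local volume. Thus it is at most $u:=(2n(n+1))^n/V$. The least common multiple of $1,\dots,\lfloor u\rfloor$ is at most $3^u$ \cite{Han}. Hence $I(K_{X_0}+\Delta_0)$ is Cartier for some positive integer $I\leq3^ur$.

Let $(\mathcal Y,\mathcal E)\to\pr^1$ be the compactified product test configuration of $(X_0,\Delta_0)$ given by $\xi$. It is locally trivial, so $I(K_{\mathcal Y/\pr^1}+\mathcal E)$ is Cartier. The intersection formula for the Futaki invariant gives
\[
0<\beta(F)=\beta(F_\xi)=-\frac{\bigl((-K_{\mathcal Y/\pr^1}-\mathcal E)^{\cdot n+1}\bigr)}{(n+1)V}\in\frac{1}{(n+1)VI^{n+1}}\Z.
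\]
Since $u\geq1$, we conclude that
\[
\hat\beta(F)\geq\frac{r^{-2n}\,3^{-(n+1)u}\,V^{n-3}}{(n+1)(5n)^{3n^2}}
\geq r^{-2n}\exp(-6n^3u)\geq r^{-2n}\exp\bigl(-(5n)^{3n}/V\bigr).\qedhere
\]
\end{proof}

\subsection{Optimality}

We prove Theorem \ref{sharp} by two examples. Let $P:=\pr(d,1,\dots,1)$, with coordinates $z,x_0,\dots,x_{n-1}$. Put
\[
Z:=\{z=0\},\quad H_i:=\{x_i=0\},\quad\partial:=Z+\sum_iH_i,\quad\Delta_*:=(1-1/d)Z,
\]
and put $t_0:=x_0^d/z$ and $t_j:=x_j/x_0$ for $1\leq j\leq n-1$. A subscript on $A$ or $\beta$ indicates the boundary. The pair $(P,\Delta_*)$ is a crepant quotient of $\pr^n$, so it is K-semistable \cite[Corollary 1.7]{Fb}. In particular $\beta_{\Delta_*}$ vanishes on toric divisors. The function $A_\partial\geq0$ vanishes exactly on toric divisors.

Let $\varphi=\sum\chi_j$ be a sum of monomials in the $t_i$ with affinely independent exponents. On a suitable toric resolution, the closure of $\{\varphi=0\}$ and the toric boundary have simple normal crossings. Hence every prime divisor $w$ over $P$ satisfies
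\begin{equation}\label{newton}
\min_jw(\chi_j)\leq w(\varphi)\leq\min_jw(\chi_j)+A_\partial(w).
\end{equation}

\begin{example}
Let $k\geq3$. Put $y_1:=t_0^kt_1$, and $y_j:=y_1^2t_{j-1}^{kd}t_j$ for $2\leq j\leq n-1$. These functions have poles only along $Z$, of order at most $2k$. For a small rational $\vartheta\in(0,1/n)$, put $\varphi:=1+\sum_jy_j$ and
\[
\Delta:=\frac12(\Delta_*+\partial)+\frac1{8k}\Bigl(\dv\varphi-\vartheta\sum_j\dv y_j\Bigr).
\]
Then $\Delta$ is effective, its smallest coefficient is $b=1/(8k)$, and $V=((n+1)/2)^n/d$. We have $A_\Delta=\frac12A_{\Delta_*}+\Psi$ and $\beta_\Delta=\frac12\beta_{\Delta_*}+\Psi$, where by \eqref{newton}
\[
\Psi(w)\geq\Bigl(\frac12-\frac1{8k}\Bigr)A_\partial(w)+\frac1{8k}\Bigl(\vartheta\sum_jw(y_j)-\min\{0,w(y_1),\dots,w(y_{n-1})\}\Bigr),
\]
with equality for toric $w$. So $\Psi\geq0$, and $\Psi(w)=0$ exactly when $w$ is toric and all $w(y_j)$ vanish. There are two such divisors $F_{\pm\xi}$, and we choose the sign so that $F_\xi(t_0)=1$. Thus $(P,\Delta)$ is a log Fano pair with $\delta=1$, whose only minimizers are $F_{\pm\xi}$. They satisfy
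\[
A_\Delta(F_{\pm\xi})\geq\frac12\sum_iF_{\pm\xi}(H_i)\geq\frac12|F_\xi(t_{n-1})|=\frac12k^{n-1}d^{n-2}>8^{-n}b^{1-n}V^{2-n}.
\]

Now replace $\Delta$ by $\Delta+\varepsilon\dv t_0$, for a small rational $\varepsilon>0$. This keeps $b$ and $V$, and it subtracts $\varepsilon w(t_0)$ from $A(w)$ and from $\beta(w)$. So $\beta(F_\xi)=-\varepsilon$, and $\delta<1$. The values of $\Psi$ have bounded denominators, so $\Psi$ has a positive lower bound away from $F_{\pm\xi}$. Also $|w(t_0)|$ is at most a constant times $A(w)$. Hence any $w\neq F_{\pm\xi}$ with $\beta(w)\leq0$ has $A(w)\geq c/\varepsilon$, with $c>0$ independent of $\varepsilon$. This proves Theorem \ref{sharp} (1).
\end{example}

\begin{example}
Let $n\geq3$, let $k>0$ be even, and let $d:=n(n-1)k$. Put $y_j:=t_{j+1}t_j^{-k}$ for $1\leq j\leq n-2$, and
\[
\varphi:=\sum_jy_j+\prod_jy_j^{-1},\qquad f:=(x_0\cdots x_{n-1})^{(n-1)k}\varphi.
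\]
Then $f$ is a polynomial of degree $d$. Put $Z':=\{z=f\}$ and $\Delta:=\frac12(Z+Z')$, and let $Z_f$ be the divisor of $f$. Let $\xi$ be the one-parameter subgroup which fixes $z/f$ and has weight $k^{j-1}$ on $t_j$ for $1\leq j\leq n-1$. It preserves $\Delta$.

We first show that $\beta_\Delta(w)\geq0$, with equality only for $w=F_{\pm\xi}$. The involution $z\mapsto f-z$ preserves $\Delta$ and commutes with $\xi$. So we may assume that $w(Z)\geq w(Z')$, and then $w(Z_f)\geq w(Z')$. Put
\[
\Gamma:=Z+\frac ndZ_f=\partial+\frac nd\dv\varphi,\qquad
\Delta':=\frac{n\Delta_*+\Gamma}{n+1}=(1-\theta)Z+\theta Z_f,
\]
where $\theta:=n/((n+1)d)<1/2$. Then
\[
\beta_\Delta(w)=\frac{n\beta_{\Delta_*}(w)+A_\Gamma(w)}{n+1}+w(\Delta'-\Delta).
\]
By \eqref{newton}, $A_\Gamma(w)\geq0$, with equality only if $w$ is toric and all $w(y_j)$ vanish. Moreover $w(\Delta'-\Delta)\geq0$, with equality only if $w(Z)=w(Z')=w(Z_f)$. Together these equalities force $w=F_{\pm\xi}$. Hence $(P,\Delta)$ is K-polystable, and $A_\Delta(F_{\pm\xi})=\sum_iF_{\pm\xi}(H_i)\geq k^{n-2}$.

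To remove the boundary, consider
\[
\tilde X:=\{p^2-p'^2=f\}\subset\pr(d/2,d/2,1,\dots,1).
\]
The map $z=p^2$ makes $(\tilde X,0)$ a crepant Galois cover of $(P,\Delta)$ of degree $4$. Let $\iota$ be the involution which changes the signs of $p'$ and $x_1$. It fixes no divisor of $\tilde X$ pointwise. K-polystability passes in both directions along crepant finite Galois covers \cite[Theorem 1.2]{LZ}. So $X:=\tilde X/\iota$ is a K-polystable Fano variety, and its volume is $V=2n^n/d$. A multiple of $\xi$ acts on $X$, so $\delta=1$.

Let $F$ be a divisor over $X$ with $\beta(F)=0$. By Theorem \ref{lxz} (1) and K-polystability, $F$ is induced by a one-parameter subgroup of $\Aut X$. A multiple of it lifts to a subgroup $\lambda$ of $\Aut\tilde X$ commuting with $\iota$. Its vector field comes from an $\iota$-invariant derivation of degree zero of $\Bbbk[p,p',x]/(p^2-p'^2-f)$. Such a derivation is linear on the $x_i$. The equation forces it to preserve the span of $p$ and $p'$. By $\iota$-invariance it is diagonal on that span.

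Hence $\lambda$ descends to $(P,\Delta)$. The divisor it induces there has $\beta_\Delta=0$, so it is $F_\xi$ or $F_{-\xi}$. Thus $F$ and one of $F_{\pm\xi}$ lie under the same divisor over $\tilde X$. By the ramification formula \cite[Proposition 5.20]{KM}, and since $k\geq2/V$, we get $A(F)\geq k^{n-2}/2\geq V^{2-n}$. This proves Theorem \ref{sharp} (2).
\end{example}

\end{document}
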